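# Stability of Klein–Gordon multi-solitons in every dimension, with no sign condition on the nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove conditional orbital stability, in the energy space, of sums of solitons with distinct velocities for energy-subcritical nonlinear Klein–Gordon equations in every dimension. All focusing pure powers are included. The initial data that stay near the multi-soliton family form a $C^1$ manifold whose codimension is the number of unstable modes. The main tool is an almost monotonicity formula in which the solution itself selects the positions of the cut-offs. The same formula gives unconditional orbital stability of multi-kinks for scalar fields on the line, including the $\phi^4$ model.

## 1. Introduction

### 1.1 Setting

We consider real solutions of
$$\Box u+u=f(u),\qquad \Box=\partial_t^2-\Delta,\quad x\in\mathbb R^d,\ d\ge1. \tag{1.1}$$
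Write $\vec u=(u,u_t)$ and $F(u)=\int_0^uf$. The norm of $\mathcal H=H^1\times L^2$ is $\|\cdot\|$, the norm of $\mathcal H_*=H^{1/2}\times H^{-1/2}$ is $\|\cdot\|_*$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. Let $N\ge2$ and assume:

**(F)** $f\in C^1(\mathbb R)$, $f(0)=0$ and $|f'(u)|\le C(|u|^{2\theta}+|u|^{p-1})$, where $p>1$, $(d-2)p<d+2$ and $0<\theta\le\min(1,\frac{p-1}2)$.

**(Q)** $q_1,\dots,q_N\in H^1\setminus\{0\}$ solve $-\Delta q+q=f(q)$, and the kernel of $\mathcal L_n=-\Delta+1-f'(q_n)$ is spanned by $\partial_1q_n,\dots,\partial_dq_n$.

Let $k_n$ be the number of negative eigenvalues of $\mathcal L_n$, with multiplicity, and let $\mathsf k=\sum k_n$. Condition (Q) is automatic when $d=1$. For $f(u)=|u|^{p-1}u$ it holds, with $k_n=1$, when each $q_n$ is plus or minus the ground state [K, CGNT].

Fix distinct velocities $\ell_n\in\mathbb R^d$ with $|\ell_n|<1$, and set $\gamma_n=(1-|\ell_n|^2)^{-1/2}$. Let $\Lambda_n$ be the linear map that multiplies $\ell_n$ by $\gamma_n$ and fixes $\ell_n^\perp$. Put
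$$Q_n=q_n\circ\Lambda_n,\qquad \vec Q_n=(Q_n,-\ell_n\cdot\nabla Q_n),\qquad \vec R(y)=\sum_n\vec Q_n(\cdot-y_n).$$
Fix $\beta>0$. We consider initial positions $y^0$ whose trajectories $x_n(t)=y^0_n+\ell_nt$ satisfy
$$|x_n(t)-x_m(t)|\ge L+\beta t\qquad(t\ge0,\ n\ne m). \tag{S}$$
Let $\mathcal D_L=\{y:|y_n-y_m|\ge L/2\text{ for }n\neq m\}$. For $h\in\mathbb R^{\mathsf k}$ write $h\cdot\vec Z=\sum h_{n,k}\vec Z^+_{n,k}(\cdot-y_n^0)$, where the $\vec Z^+_{n,k}$ are the explicit unstable directions defined in §2.3.

### 1.2 Previous results

Solutions converging to a multi-soliton were constructed by Côte and Muñoz [CMu] and by Côte and Martel [CM]. Nakanishi and Schlag [NS] constructed the centre-stable manifold of one soliton. I know of two stability results for several solitons.

* **Yuan [Y]** treats $d=1$ and $f(u)=|u|^{p-1}u-|u|^{p_0-1}u$ with $1<p_0<p$. He shows that for each small perturbation *some* choice of the unstable parameters gives a solution that stays near the multi-soliton. His proof needs the defocusing condition $uf(u)-2F(u)\le0$ near $u=0$, which fails for every focusing pure power.
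* **Chen and Jendrej [CJ1]** treat $d=3$, $f(u)=u^3$ and ground states, under (S). They construct a Lipschitz centre-stable manifold of codimension $N$ and prove scattering on it. They use global Strichartz estimates and the absence of gap eigenvalues and threshold resonances. They expect their method to extend to mass-supercritical powers in $d\ge3$ under the same spectral condition.

### 1.3 New results

**Theorem A.** *Assume (F) and (Q), and fix the $\ell_n$ and $\beta$. There are positive constants $c_0,C_0,L_0,\delta_0,h_0,\eta_0$ with the following property. For every $L\ge L_0$ and every $y^0$ satisfying (S), there is a $C^1$ map*
$$\mathbf h:\{\vec\varepsilon\in\mathcal H:\|\vec\varepsilon\|<\delta_0\}\to\{h\in\mathbb R^{\mathsf k}:|h|<h_0\}$$
*such that, for $\|\vec\varepsilon\|<\delta_0$ and $|h|\le h_0$, the solution of (1.1) with*
$$\vec u(0)=\vec R(y^0)+\vec\varepsilon+h\cdot\vec Z \tag{1.2}$$
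*behaves as follows.*

*(a) If $h=\mathbf h(\vec\varepsilon)$, then $u$ exists for all $t\ge0$. There is a $C^1$ path $y(t)\in\mathcal D_L$ such that, for all $t\geq0$,*
$$|h|+|y(0)-y^0|+|\dot y(t)-\ell|+\|\vec u(t)-\vec R(y(t))\|\le C_0\big(\|\vec\varepsilon\|+e^{-c_0L}\big)<\eta_0 .$$

*(b) If $h\ne\mathbf h(\vec\varepsilon)$, then $\inf_{y\in\mathcal D_L}\|\vec u(t)-\vec R(y)\|>\eta_0$ at some time $t>0$ in the lifespan of $u$.*

*Moreover, $|\mathbf h(\vec\varepsilon)-\mathbf h(\vec\varepsilon\,')|\le C_0\|\vec\varepsilon-\vec\varepsilon\,'\|_*$.*

Restrict $\vec\varepsilon$ to a closed complement of $\{h\cdot\vec Z\}$. The theorem then says that the data near $\vec R(y^0)$ whose solutions remain within $\eta_0$ of the multi-soliton family form a $C^1$ submanifold of codimension $\mathsf k$.

Theorem A contains Yuan's theorem: in $d=1$, ordered positions and velocities satisfy (S), and our $\vec Z^+$ is his. It goes beyond [Y] and [CJ1] in three ways.

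1. It holds in every dimension and for every energy-subcritical power, with no sign condition. It covers, for example, the focusing quadratic and cubic equations in one and two dimensions.
2. Internal modes, threshold resonances and several unstable modes per soliton are allowed.
3. The unstable parameters are unique and depend on the perturbation in a $C^1$ way. Yuan proves only existence, and the theorem of [CJ1] gives Lipschitz regularity.

Unlike [CJ1], we do not prove scattering.

The method also applies to
$$u_{tt}-u_{xx}+U'(u)=0,\qquad x\in\mathbb R,\quad U\in C^3(\mathbb R). \tag{1.3}$$
Let $\omega_0,\dots,\omega_N$ satisfy $U(\omega_j)=U'(\omega_j)=0<U''(\omega_j)$. Assume that $\omega_{n-1}\ne\omega_n$ and that $U>0$ strictly between them. Let $q_n$ be the static kink from $\omega_{n-1}$ to $\omega_n$, and define $\vec Q_n$ as above. In this setting put
$$\vec R(y)=(\omega_0,0)+\sum_n\big(\vec Q_n(\cdot-y_n)-(\omega_{n-1},0)\big).$$

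**Theorem B.** *Let $-1<\ell_1<\dots<\ell_N<1$. There are $c_0,C_0,L_0,\delta_0>0$ such that the following holds. If $y^0_{n+1}-y^0_n\ge L\ge L_0$ and $\|\vec\varepsilon\|<\delta_0$, the solution of (1.3) with data $\vec R(y^0)+\vec\varepsilon$ exists for all $t\ge0$. For some $C^1$ path $y$ and all $t\ge0$,*
$$|y(0)-y^0|+|\dot y(t)-\ell|+\|\vec u(t)-\vec R(y(t))\|\le C_0\big(\|\vec\varepsilon\|+e^{-c_0L}\big).$$

Orbital stability of one kink is classical [HPW, KMMV], and pure multi-kinks were constructed in [CJ2]. The energy-space stability results I know for several kinks concern special models, such as sine-Gordon 2-solitons [MP] and two slow $\phi^6$ kinks [Mo].

### 1.4 The idea

As in [MMT, Y], we use a combination of localized energies and momenta. Its time derivative contains $F(u)-\frac12uf(u)$, integrated over the walls that separate the solitons and divided by their width. The width is at most of order $t$, so smallness of $u$ gives only a non-integrable $O(1/t)$ bound. Yuan's hypothesis gives this term a favourable sign.

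We instead choose the walls at each time by minimizing a penalized time primitive of the functional. Minimality forces the energy on the walls to decay like a power of $t$, which makes the bad term integrable. The walls may jump, but a minimum of concave functions is concave, so the jumps have the favourable sign.

Several ingredients are borrowed. The correction term in (4.5) is of Morawetz type, and a version of it appears in [Y]. The mollified minimum is in the spirit of Graf's construction [G], and the penalized minimum is an inf-convolution as in [LL]. The shooting argument follows [CMM]. The cone argument goes back to Hadamard; see [BJ, NS].

## 2. Preliminaries

Constants $c,C$ depend only on $d$, $f$, the $q_n$, the $\ell_n$ and $\beta$, unless stated otherwise. Increasing $p$ if necessary, we assume $(p-1)(d+1)\ge4$.

### 2.1 Local theory

We use two standard results.

* **Well-posedness [GV].** Equation (1.1) is locally well posed in $\mathcal H$, with continuous dependence, and a solution continues while $\|\vec u\|$ stays bounded. If $2\le\mathsf m<\infty$ and $(d-2)\mathsf m<2(d+1)$, then $\|u\|_{L^{\mathsf m}(I\times\mathbb R^d)}$ is bounded in terms of $|I|$ and $\sup_I\|\vec u\|$.
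* **Strichartz estimate [St].** Let $d\ge2$ and $r=\frac{2(d+1)}{d-1}$. If $\Box w+w=G_1+G_2$, then
$$\sup_t\|\vec w\|_*+\|w\|_{L^r_{t,x}}\le C\big(\|\vec w(t_0)\|_*+\|G_1\|_{L^1_tL^2_x}+\|G_2\|_{L^{r'}_{t,x}}\big).$$

For a bounded interval $I$, let $\mathcal V(I)=(L^\infty+L^{(d+1)/2})(I\times\mathbb R^d)$. When $d=1$, take $\mathcal V=L^\infty$ and omit all $L^r$ norms. We record two consequences.

**(P1)** *For $V$ in a bounded subset of $\mathcal V(I)$, the equation $\Box w+w=Vw$ is well posed, with $\sup_I\|\vec w\|_*+\|w\|_{L^r}\lesssim\|\vec w(t_0)\|_*$. The solution operator is a Lipschitz function of $V$.*

This follows from Hölder's inequality, since $\frac1{r'}-\frac1r=\frac2{d+1}$, after subdividing $I$.

**(P2)** *For $v,\tilde v$ bounded in $L^\infty_tH^1$ and in the spaces $L^{\mathsf m}$ above, $\|f'(v)-f'(\tilde v)\|_{\mathcal V(I)}\to0$ uniformly as $\|v-\tilde v\|_{L^\infty_tH^1}\to0$.*

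Indeed, fix a subcritical $p_1>p$. For every $\epsilon>0$,
$$|f'(v)-f'(\tilde v)|\le\epsilon\big(1+|v|^{p_1-1}+|\tilde v|^{p_1-1}\big)+C_\epsilon|v-\tilde v|^{p-1},$$
and $v-\tilde v\to0$ in $L^{(p-1)(d+1)/2}$ by interpolation. For $d=1$ use $H^1\subset L^\infty$.

### 2.2 Conservation laws

Set
$$e=\tfrac12(u_t^2+|\nabla u|^2+u^2)-F(u),\qquad P=-u_t\nabla u,\qquad \lambda=u_t^2-e .$$
These are continuous in $t$ with values in $L^1$. In the sense of distributions,
$$\partial_te+\operatorname{div}P=0,\qquad \partial_tP+\operatorname{div}(\nabla u\otimes\nabla u)+\nabla\lambda=0. \tag{2.1}$$

To justify (2.1) at this regularity, let $u^\epsilon$ be the translate of $u$ by $\epsilon$ along a space-time axis, and let $w=u^\epsilon-u$. Multiply the sum of the equations for $u^\epsilon$ and $u$ by $w/(2\epsilon)$. After integration by parts against a test function, the quadratic terms converge to those of (2.1). The nonlinear term equals
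$$\epsilon^{-1}(F(u^\epsilon)-F(u))+O\big(\epsilon^{-1}(1+|u|^{p-1}+|u^\epsilon|^{p-1})w^2\big).$$
By (P1), on a compact time interval the integral of the error is at most
$$C\epsilon^{-1}\|\vec w(t_0)\|_*^2\le C\epsilon^{-1}\|\vec w(t_0)\|_{L^2\times H^{-1}}\|\vec w(t_0)\|\to0 .$$

### 2.3 One soliton

The following material is essentially that of [CM, §2]. We include a short proof because our $f$ is more general. Drop the index $n$, and set
$$H=\begin{pmatrix}-\Delta+1-f'(Q)&-\ell\cdot\nabla\\ \ell\cdot\nabla&1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
In the variable $x-\ell t$, the linearized flow is $\partial_t\vec v=JH\vec v$. Also $H\partial_j\vec Q=0$.

Let $\psi_k$ be an orthogonal basis of negative eigenfunctions, $\mathcal L\psi_k=-\nu_k^2\psi_k$ with $\nu_k>0$. Put $\alpha_k=\nu_k/\gamma$ and
$$Y_k^\pm=e^{\mp\nu_k\gamma\,\ell\cdot x}\psi_k(\Lambda x),\qquad \vec Y_k^\pm=(Y_k^\pm,\ \pm\alpha_kY^\pm_k-\ell\cdot\nabla Y_k^\pm),\qquad \vec Z_k^\pm=-J\vec Y_k^\mp .$$
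Boosting the solutions $e^{\pm\nu_kt}\psi_k$ gives $JH\vec Y^\pm_k=\pm\alpha_k\vec Y_k^\pm$. Hence
$$H\vec Y_k^\mp=\mp\alpha_k\vec Z_k^\pm,\qquad \langle JH\vec v,\vec Z_k^\pm\rangle=\pm\alpha_k\langle\vec v,\vec Z^\pm_k\rangle,\qquad\langle\partial_j\vec Q,\vec Z_k^\pm\rangle=0. \tag{2.2}$$

By elliptic regularity and Agmon's estimates, $|q|\le Ce^{-c|x|}$, $e^{c|x|}\partial^aq\in L^2$ for $|a|\le3$, and $e^{\nu_k|x|}\partial^a\psi_k\in L^2$ for $|a|\le2$. Since $\gamma\ell\cdot x=\ell\cdot\Lambda x$ and $|\ell|<1$, the $Y_k^\pm$ decay exponentially in $H^2$.

**Lemma 1.** *The matrix $\langle\vec Y_k^+,\vec Z_{k'}^+\rangle$ is invertible, and*
$$\langle H\vec v,\vec v\rangle\ge c\|\vec v\|^2-C\sum_{k,\pm}\langle\vec v,\vec Z_k^\pm\rangle^2-C\sum_j\langle\vec v,\partial_j\vec Q\rangle^2 .$$

*Proof.* With $\tilde v=v_1\circ\Lambda^{-1}$,
$$\langle H\vec v,\vec v\rangle=\gamma^{-1}\langle\mathcal L\tilde v,\tilde v\rangle+\|v_2+\ell\cdot\nabla v_1\|_{L^2}^2 .$$
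So the form is coercive on a closed subspace of codimension $k_n+d$. Any subspace on which it is nonpositive therefore has dimension at most $k_n+d$.

The operator $JH$ is antisymmetric for this form. Thus the form vanishes on $E=\operatorname{span}(\vec Y_k^+,\partial_j\vec Q)$, which has dimension $k_n+d$, and on $E^-=\operatorname{span}(\vec Y_k^-)$. It follows that any $\vec v$ that is $H$-orthogonal to $E$ and satisfies $\langle H\vec v,\vec v\rangle\le0$ belongs to $E$.

Since $E^-\cap E=\{0\}$, the matrix $\langle \vec Y_k^+,H\vec Y^-_{k'}\rangle$ is invertible. By (2.2), this is the first claim.

Suppose $\vec v$ is orthogonal to all $\vec Z_k^\pm$ and $\partial_j\vec Q$, and $\langle H\vec v,\vec v\rangle\le0$. Then $\vec v\in E$, and the first claim and (2.2) give $\vec v=0$. Finally, a bounded positive definite form that is coercive on a closed subspace of finite codimension is coercive. ∎

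## 3. Modulation and coercivity

Let $\bar\gamma=\max\gamma_n$ and $\bar\ell=\max(\frac12,|\ell_1|,\dots,|\ell_N|)$. For $n\ne m$ we have $\gamma_n\gamma_m(1-\ell_n\cdot\ell_m)>1$. We may therefore fix $\rho>0$ with
$$11\bar\gamma\rho\le\min\Big\{1,\ \beta,\ \min_{n\ne m}\big(\gamma_m(1-\ell_n\cdot\ell_m)-\gamma_n^{-1}\big)\Big\}. \tag{3.1}$$
Define the *cores* and the *exterior region* by
$$B_n(t)=\{|x-x_n(t)|<2\rho(t+L)\},\qquad \Omega(t)=\{|x-x_n(t)|\ge\rho(t+L)\text{ for all }n\}.$$
Let $\eta_1>0$ be a small constant. We write $o(1)$ for quantities that tend to $0$ uniformly as $\eta_1\to0$ and $L\to\infty$.

### 3.1 Modulation

Let $\vec u(0)$ be close to $\vec R(y^0)$. The implicit function theorem gives a $C^1$ path $y(t)$, depending continuously on the data, such that
$$\vec u=\vec R(y)+\vec g,\qquad\langle\vec g,\partial_j\vec Q_n(\cdot-y_n)\rangle=0\quad\text{for all }j,n, \tag{3.2}$$
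$$|y(0)-y^0|+\|\vec g(0)\|\le C\|\vec u(0)-\vec R(y^0)\|. \tag{3.3}$$
This decomposition continues while $\vec g$ is small and $y$ is in the interior of $\mathcal D_L$. We call $u$ *modulated* on an interval starting at $0$ if $|y(0)-y^0|\le\eta_1$ and $\|\vec g\|\le\eta_1$ there.

Put
$$a^\pm_y(\vec v)=\big(\langle\vec v,\vec Z_{n,k}^\pm(\cdot-y_n)\rangle\big)_{n,k},\qquad a^\pm(t)=a^\pm_{y(t)}(\vec g(t)).$$
Let $\alpha=\operatorname{diag}(\alpha_{n,k})$ and $\alpha_0=\min\alpha_{n,k}$.

**Lemma 2.** *A modulated solution satisfies*
$$|\dot y-\ell|\le C(\|\vec g\|+e^{-cL}),\qquad|\dot a^\pm\mp\alpha a^\pm|\le o(1)\|\vec g\|+Ce^{-cL}. \tag{3.4}$$
*In particular $|y_n(t)-x_n(t)|\le\frac\rho2(t+L)$, so $y$ never reaches $\partial\mathcal D_L$.*

*Proof.* Let $R$ be the first component of $\vec R(y)$. Suppress the translations by $y_n$, and write $V_n=f'(Q_n)$. Then
$$\partial_t\vec g=\Big(g_2,\ \Delta g_1-g_1+\sum V_ng_1+\mathcal N\Big)+\sum(\dot y_n-\ell_n)\cdot\nabla\vec Q_n,$$
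where $\mathcal N=f(R+g_1)-\sum f(Q_n)-\sum V_ng_1$. We have
$$\Big|f(R)-\sum f(Q_n)\Big|+\Big|F(R)-\sum F(Q_n)\Big|\le C\sum_{n\ne m}\min(|Q_n|,|Q_m|), \tag{3.5}$$
and the right side is $O(e^{-cL})$ in $L^1\cap L^\infty$. Also, for every $\epsilon>0$,
$$\Big\|f'(R)-\sum V_n\Big\|_{L^\infty}=o(1),\qquad|f(R+g_1)-f(R)-f'(R)g_1|\le\epsilon|g_1|+C_\epsilon|g_1|^p. \tag{3.6}$$
Since $L^{(p+1)/p}\subset H^{-1}$, it follows that $\|\mathcal N\|_{H^{-1}}\le o(1)\|\vec g\|+Ce^{-cL}$.

Differentiating the orthogonality conditions gives a linear system for $\dot y-\ell$. Its matrix is a fixed Gram matrix plus $o(1)$, and its right side is $O(\|\vec g\|+e^{-cL})$. This proves the first bound. The second follows by differentiating $a^\pm$ and using (2.2), the first bound, and $\|V_m\vec Z_{n,k}^\pm\|_{L^2}=o(1)$ for $m\ne n$. ∎

We need four static estimates. Taylor's formula and (2.2) give, for $y\in\mathcal D_L$, $|y-y'|\le1$ in the first estimate, and $|y-y^0|\le1$ in the second,
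$$|a_y^+(\vec R(y')-\vec R(y))|\le C(|y-y'|+e^{-cL})|y-y'|, \tag{3.7}$$
$$a_y^+(h\cdot\vec Z)=\mathsf Gh+O\big((|y-y^0|+e^{-cL})|h|\big). \tag{3.8}$$
Here $\mathsf G$ is a fixed positive definite Gram matrix.

Next, for $L$ large,
$$\|\vec R(y)-\vec R(y')\|_*\ge c\min(1,|y-y'|)\qquad(y,y'\in\mathcal D_L). \tag{3.9}$$
For small $|y-y'|$, pair with the $\partial_j\vec Q_n(\cdot-y_n)$. For the remaining case, suppose the left side tends to $0$ along a sequence with $L\to\infty$. Translating by $y_n$ and taking weak limits shows that $\vec Q_n$ is a translate of some $\vec Q_m$. The pair $\vec Q_m$ determines $\ell_m$, so $m=n$ and $y_n'-y_n\to0$. This proves (3.9).

Finally, a modulated solution satisfies
$$\inf_{y'\in\mathcal D_L}\|\vec u-\vec R(y')\|\ge c\|\vec g\|. \tag{3.10}$$
Indeed, let $\vec u=\vec R(y')+\vec g\,'$ with $\|\vec g\,'\|\le\|\vec g\|$. Then $|y-y'|$ is small by (3.9). Pairing with the $\partial_j\vec Q_n(\cdot-y_n)$ gives $|y-y'|\le C\|\vec g\,'\|$, and hence $\|\vec g\|\le C\|\vec g\,'\|$.

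### 3.2 Coercivity

Call a measurable field $X=(X_0,X'):\mathbb R^d\to\mathbb R\times\mathbb R^d$ *admissible at time $t$* if
$$1\le X_0\le\bar\gamma,\qquad|X'|\le\bar\ell X_0,\qquad X=\gamma_n(1,\ell_n)\ \text{ on }B_n(t).$$
The first two conditions define a convex set of values. Put
$$\mathcal E_X(\vec u)=\int(X_0\,e-X'\cdot P)\,dx,\qquad \mathcal E_*=\sum_n\mathcal E_{\gamma_n(1,\ell_n)}(\vec Q_n).$$

**Lemma 3.** *If $u$ is modulated and $X$ is admissible at time $t$, then at that time*
$$c\|\vec g\|^2-C(|a^+|^2+|a^-|^2+e^{-cL})\le\mathcal E_X(\vec u)-\mathcal E_*\le C(\|\vec g\|^2+e^{-cL}).$$

*Proof.* The profile $\vec Q_n$ is a critical point of $\mathcal E_{\gamma_n(1,\ell_n)}$, with Hessian $\gamma_nH_n$. By Lemma 2, $X=\gamma_n(1,\ell_n)$ on $\{|x-y_n|\le\rho L\}$. Exponential decay and (3.5) therefore give
$$\mathcal E_X(\vec R)=\mathcal E_*+O(e^{-cL}),\qquad|\mathcal E_X'(\vec R)\vec g|\le Ce^{-cL}\|\vec g\|.$$
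With (3.6) we obtain
$$\mathcal E_X(\vec u)=\mathcal E_*+\tfrac12\mathcal Q(\vec g)+o(1)\|\vec g\|^2+O(e^{-cL}),$$
$$\mathcal Q(\vec g)=\int X_0\Big(g_2^2+|\nabla g_1|^2+\big(1-\textstyle\sum V_n\big)g_1^2\Big)+2g_2\,X'\cdot\nabla g_1 .$$
The upper bound follows.

For the lower bound, choose $\vartheta_0,\dots,\vartheta_N$ with $\sum\vartheta_n^2=1$ and $|\nabla\vartheta_n|\le C/L$. For $n\ge1$, require $\vartheta_n=1$ on $\{|x-y_n|\le\rho L/2\}$ and $\vartheta_n=0$ outside $\{|x-y_n|\le\rho L\}$. Up to errors $o(1)\|\vec g\|^2$,
$$\mathcal Q(\vec g)=\sum_{n\ge0}\mathcal Q(\vartheta_n\vec g),\qquad\mathcal Q(\vartheta_0\vec g)\ge(1-\bar\ell)\|\vartheta_0\vec g\|^2,\qquad\mathcal Q(\vartheta_n\vec g)=\gamma_n\langle H_n\vartheta_n\vec g,\vartheta_n\vec g\rangle,$$
where $H_n$ is centred at $y_n$. Apply Lemma 1 and (3.2). Removing $\vartheta_n$ changes each scalar product in Lemma 1 by $o(1)\|\vec g\|$. ∎

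## 4. Almost monotonicity

Let $K\ge1$. Call an interval $[t_1,t_2]\subset[0,\infty)$

* *short* if $t_2-t_1\le(t_1+L)/K$;
* *long* if $t_1\ge L$ and, for each pair $n,m$, either $|y_n^0-y_m^0|\le\rho t_1$ or $|y^0_n-y_m^0|\ge20Kt_2$.

Both properties pass to subintervals.

**Proposition 4.** *Let $\sigma=\theta/9$, let $\eta>0$ be small and let $L$ be large. Let $u$ solve (1.1) on a short or long interval $[t_1,t_2]$, with*
$$\int_{\Omega(t)}(u_t^2+|\nabla u|^2+u^2)\,dx\le\eta^2\qquad(t_1\le t\le t_2). \tag{4.1}$$
*Then there are fields $X^1$ and $X^2$, admissible at $t_1$ and $t_2$ respectively, such that*
$$\mathcal E_{X^2}(\vec u(t_2))\le\mathcal E_{X^1}(\vec u(t_1))+C(K^{-1}+L^{-\sigma})\eta^2 .$$
*The constant $C$ does not depend on $K$.*

We use an elementary lemma.

**Lemma 5.** *Let $\mathcal A(t,b)$ be continuous on $[t_1,t_2]\times\mathcal K$, with $\mathcal K$ compact, and $C^2$ in $t$. Let $k$ be continuous. Suppose that $\partial_t^2\mathcal A(t,b)\le k(t)$ whenever $b$ minimizes $\mathcal A(t,\cdot)$. If $b_i$ minimizes $\mathcal A(t_i,\cdot)$ for $i=1,2$, then*
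$$\partial_t\mathcal A(t_2,b_2)\le\partial_t\mathcal A(t_1,b_1)+\int_{t_1}^{t_2}k .$$

*Proof.* Subtracting a second primitive of $k$, we may assume $k=0$. The function $\mathcal B(t)=\min_b\mathcal A(t,b)$ is continuous.

Let $\epsilon>0$ and let $l$ be affine. Suppose $\mathcal B-\epsilon t^2-l$ has an interior local minimum at $t_0$, and let $b_0$ be a minimizer at $t_0$. Then $\mathcal A(\cdot,b_0)-\epsilon t^2-l$ also has a local minimum at $t_0$. This is impossible, since its second derivative there is negative. Hence $\mathcal B-\epsilon t^2$ is concave for every $\epsilon>0$, and so is $\mathcal B$.

Since $\mathcal A(\cdot,b_i)$ touches $\mathcal B$ from above at $t_i$,
$$\partial_t\mathcal A(t_2,b_2)\le\mathcal B'(t_2-)\le\mathcal B'(t_1+)\le\partial_t\mathcal A(t_1,b_1).\qquad∎$$

*Proof of Proposition 4.* Tile $\mathbb R^d$ by unit cubes. At time $t$, consider the cubes $\mathsf C$ not contained in a core. They lie in $\Omega(t)$, so the numbers $\epsilon_{\mathsf C}=\int_{\mathsf C}(u_t^2+|\nabla u|^2+u^2)$ have sum at most $\eta^2$. By (F) and Sobolev's inequality on a cube,
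$$\int_{\mathsf C}(|F(u)|+|uf(u)|)\le C\epsilon_{\mathsf C}^{1+\theta},\qquad\int_{\mathsf C}e\ge\tfrac14\epsilon_{\mathsf C},\qquad\int_{\mathsf C}|e|\le\epsilon_{\mathsf C}. \tag{4.2}$$
In particular, all the densities in (2.1) have $L^1$ norm $O(\eta^2)$ outside the cores.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{|x|\le2\}$ and to $0$ on $\{|x|\ge3\}$. Set
$$\chi_n(t,x)=\chi\Big(\frac{x-x_n(t)}{\rho(t+L)}\Big).$$
The $\chi_n$ have disjoint supports, and $|D^j\chi_n|\le C_j(t+L)^{-j}$, where $D=D_{t,x}$.

On a short interval take $X=(1,0)+\sum\chi_n\big(\gamma_n(1,\ell_n)-(1,0)\big)$. By (2.1), $|\frac d{dt}\mathcal E_X|\le C\eta^2/(t+L)$, which proves the claim.

From now on the interval is long. Put $S=Kt_2$, so that $L\le t\le S$.

**Step 1: truncated proper times.** Let $\zeta_n$ be the convolution of
$$\max\{-3,\ \min\{\ell_n\cdot x,\ 5-|x|/2\}\}$$
with an even nonnegative mollifier supported in the unit ball. Then $|\nabla\zeta_n|\le\bar\ell$, $\zeta_n=\ell_n\cdot x$ for $|x|\le2$, and $\zeta_n=-3$ for $|x|\ge17$. Define
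$$\tau_n(t,x)=\gamma_n\Big(t-S\,\zeta_n\Big(\frac{x-y_n^0}{S}\Big)\Big).$$
We claim that on $B_n(t)$,
$$\tau_n=\gamma_n\big(t-\ell_n\cdot(x-y_n^0)\big),\qquad\tau_m-\tau_n\ge\rho t\quad(m\ne n). \tag{4.3}$$

Let $x\in B_n(t)$. First suppose $|y_m^0-y_n^0|\le\rho t_1$, which includes $m=n$. Then $|x-y_m^0-\ell_nt|\le5\rho t$, so $|x-y_m^0|\le2S$ and $\tau_m$ is given by the affine formula. Thus
$$|\tau_m-\gamma_m(1-\ell_m\cdot\ell_n)t|\le5\bar\gamma\rho t,$$
and (3.1) gives (4.3). Otherwise $|x-y_m^0|\ge18S$. Then $\tau_m=\gamma_m(t+3S)\ge4t$, while $\tau_n\le2t$. This proves the claim.

**Step 2: a smooth minimum.** Let $\varrho$ be a smooth even probability density supported in $[-1,1]^N$. For $z\in\mathbb R^N$ and $s>0$, set
$$M(z,s)=\int\min_n(z_n-s\xi_n)\,\varrho(\xi)\,d\xi .$$
Let $\operatorname{gap}z$ be the difference between the two smallest coordinates of $z$. The function $M$ has these properties.

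* It is jointly concave in $(z,s)$, and $|M-\min z|\le s$.
* The derivatives $\partial_{z_n}M$ are nonnegative and have sum $1$.
* It equals $\min z$ when $\operatorname{gap}z\ge2s$.
* It is smooth, and $|D_{z,s}^jM|\le C_js^{1-j}$ for $j\ge1$. To see this, differentiate the kernel $s^{-N}\varrho(\cdot/s)$, whose derivatives have mean zero.

With $\mathbf e_n$ the coordinate vectors, define
$$\Psi(z,s)=\frac1s\sum_n\big[2M(z,s)-M(z+7s\mathbf e_n,s)-M(z-7s\mathbf e_n,s)\big].$$
Every summand is nonnegative, $|\nabla_z\Psi|\le C/s$, and $\Psi=0$ when $\operatorname{gap}z\ge9s$.

Moreover, $\Psi\ge1$ when $\operatorname{gap}z\le2s$. Indeed, if $z_n$ is the smallest coordinate, the $n$-th bracket is at least
$$2z_n-(z_n+2s)-(z_n-7s)-4s=s.$$

**Step 3: the weights and the functional.** For $b\in\mathbb R^N$ with $|b|\le1$, put
$$s=t^{2/3},\qquad z=\tau(t,x)+t^{1-\sigma}b,\qquad\Theta=(z,s),\qquad\phi_b=M(\Theta)-t^{1-\sigma}\sum_nb_n\chi_n .$$
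On $B_n(t)$, (4.3) gives $z_m-z_n\ge\rho t-2t^{1-\sigma}>9s$ for $m\neq n$. So on $B_n(t)$ we have $\Psi(\Theta)=0$ and $\phi_b=\tau_n$, which is affine and independent of $b$.

Define the *wall* $\mathcal W=\{x:\operatorname{gap}z\le2s\}$, and let $k(t)=S^{-1}+t^{-1-\sigma}$. We have $|D^j\Theta|\le Ct^{1-j}$ for $1\le j\le4$, and $|D^2\Theta|\le Ck$. The chain rule gives
$$D^2\phi_b=(D\Theta)^{T}D^2M(\Theta)\,D\Theta+O(k).$$
The first term is negative semidefinite and vanishes off $\mathcal W$. Therefore
$$D^2\phi_b\le Ck\,\mathrm{Id},\qquad|\Box\phi_b|\le Cs^{-1}\mathbf 1_{\mathcal W}+Ck,\qquad|D^j\phi_b|\le Cs^{1-j}\quad(1\le j\le4). \tag{4.4}$$

Each $\phi_b$ is bounded in $x$. For a constant $\Gamma$ fixed below, define
$$\mathcal A(t,b)=\int e\,\phi_b\,dx+\frac14\int u^2\,\Box\phi_b\,dx+\Gamma\eta^2t^{1-\sigma}|b|^2 . \tag{4.5}$$
The second term and its first time derivative are $O(\eta^2/s)$, because $\Box\phi_b$ vanishes on the cores.

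**Step 4: time derivatives at fixed $b$.** Let $\mathsf v=(u_t,-\nabla u)$. By (2.1),
$$\frac d{dt}\int e\phi_b=\int(e\,\partial_t\phi_b+P\cdot\nabla\phi_b),\qquad\frac{d^2}{dt^2}\int e\phi_b=\int\big(D^2\phi_b(\mathsf v,\mathsf v)-\lambda\,\Box\phi_b\big). \tag{4.6}$$
Set $G(u)=F(u)-\frac12uf(u)$ and $\psi=\Box\phi_b$. Equation (1.1) gives
$$\frac14\frac{d^2}{dt^2}\int u^2\psi=\int(\lambda-G(u))\psi+\int\Big(uu_t\psi_t-\tfrac12u\nabla u\cdot\nabla\psi+\tfrac14u^2\psi_{tt}\Big).$$
The last integral is $O(\eta^2s^{-2})=O(\eta^2k)$. The terms containing $\lambda$ cancel in $\partial_t^2\mathcal A$, and the last term of (4.5) is concave in $t$. Since $D^2\phi_b$ vanishes on the cores, (4.2) and (4.4) yield
$$\partial_t^2\mathcal A(t,b)\le C\eta^2k(t)+\frac Cs\int_{\mathcal W}|G(u)|\,dx. \tag{4.7}$$

**Step 5: a minimizing wall carries little energy.** The function $\phi_b-\phi_0$ is $O(t^{1-\sigma})$ and vanishes on the cores. Hence
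$$\mathcal A(t,b)-\mathcal A(t,0)\ge(\Gamma|b|^2-C_*)\eta^2t^{1-\sigma},$$
with $C_*$ independent of $\Gamma$. Fix $\Gamma=4C_*$. Then every minimizer $b$ of $\mathcal A(t,\cdot)$ on the unit ball satisfies $|b|\le\frac12$.

Let $b$ be a minimizer, and let $\varpi=7st^{\sigma-1}$. For $L$ large, $\varpi\le\frac12$. The term of $\phi_b$ containing the $\chi_n$ is linear in $b$, so
$$\begin{aligned}0&\le\sum_n\big[\mathcal A(t,b+\varpi\mathbf e_n)+\mathcal A(t,b-\varpi\mathbf e_n)-2\mathcal A(t,b)\big]\\&=-s\int e\,\Psi(\Theta)\,dx+O(\eta^2/s)+2N\Gamma\eta^2t^{1-\sigma}\varpi^2 .\end{aligned}$$
Thus $\int e\,\Psi(\Theta)\,dx\le C\eta^2t^{\sigma-1/3}$.

The weight $\Psi(\Theta)$ is nonnegative and vanishes on the cores. It is at least $1$ on $\mathcal W$, and it oscillates by at most $C/s$ on each cube. By (4.2),
$$\int e\,\Psi(\Theta)\,dx\ge\sum_{\mathsf C}\Big(\frac14\max_{\mathsf C}\Psi(\Theta)-\frac Cs\Big)\epsilon_{\mathsf C}\ge\frac14\sum_{\mathsf C\cap\mathcal W\ne\emptyset}\epsilon_{\mathsf C}-\frac{C\eta^2}s .$$
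We conclude that
$$\sum_{\mathsf C\cap\mathcal W\ne\emptyset}\epsilon_{\mathsf C}\le C\eta^2t^{\sigma-1/3}.$$
Using (4.2) again, with $\theta\le1$ and $\theta/3=3\sigma$,
$$\frac1s\int_{\mathcal W}|G(u)|\le Ct^{-2/3}\big(\eta^2t^{\sigma-1/3}\big)^{1+\theta}\le C\eta^2t^{-1+\sigma(1+\theta)-\theta/3}\le C\eta^2t^{-1-\sigma}.$$
By (4.7), $\partial_t^2\mathcal A(t,b)\le C\eta^2k(t)$ at every minimizer.

**Step 6: conclusion.** Let $b_i$ be a minimizer at $t_i$. Lemma 5 gives
$$\partial_t\mathcal A(t_2,b_2)\le\partial_t\mathcal A(t_1,b_1)+C(K^{-1}+L^{-\sigma})\eta^2 .$$
For given $(t,b)$, set
$$X=\sum_n\partial_{z_n}M(\Theta)\,(\partial_t\tau_n,-\nabla\tau_n).$$
This field is a convex combination of the vectors $\gamma_n(1,\nabla\zeta_n)$, and it equals $\gamma_n(1,\ell_n)$ on $B_n(t)$. So it is admissible.

The difference $(\partial_t\phi_b,-\nabla\phi_b)-X$ is $O(t^{-\sigma})$ and vanishes on the cores. By (4.5) and (4.6),
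$$\partial_t\mathcal A(t,b)=\mathcal E_X(\vec u(t))+O(\eta^2t^{-\sigma}).$$
The proposition follows. ∎

## 5. Existence of trapped solutions

**Proposition 6.** *For $\eta_1$ small and $L$ large, every solution modulated on $[0,T_*]$ satisfies*
$$\sup_{[0,T_*]}\|\vec g\|\le C\Big(\|\vec g(0)\|+\sup_{[0,T_*]}|a^+|+e^{-cL}\Big),$$
*with $C$ independent of $T_*$, $L$ and $y^0$.*

*Proof.* Let $I=[t_1,t_2]\subset[0,T_*]$ be short or long. By Lemma 2, (4.1) holds on $I$ with $\eta=\sup_I\|\vec g\|+Ce^{-cL}$. Integrating (3.4) gives, on $I$,
$$|a^-|\le C\|\vec g(t_1)\|+o(1)\eta+Ce^{-cL}.$$
For $t\in I$, apply Proposition 4 on $[t_1,t]$ and Lemma 3 at both endpoints:
$$\|\vec g(t)\|^2\le C\big(\|\vec g(t_1)\|^2+|a^+(t)|^2+e^{-cL}\big)+C\big(K^{-1}+o(1)\big)\eta^2 .$$
Fix $K$ large, take the supremum over $t$, and absorb the last term. This gives
$$\sup_I\|\vec g\|\le C\Big(\|\vec g(t_1)\|+\sup_I|a^+|+e^{-cL}\Big). \tag{5.1}$$

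It remains to split $[0,T_*]$ into boundedly many short or long intervals. Let $d_{nm}=|y_n^0-y_m^0|$. Consider $[0,L]$ and the intervals $[d_{nm}/(20K),\,d_{nm}/\rho]$ for $n\neq m$. Each is a union of at most $C(K,\rho)$ short intervals. The rest of $[0,T_*]$ consists of at most $N^2$ intervals, whose closures are long. Iterating (5.1) completes the proof. ∎

**Proposition 7.** *For $\|\vec\varepsilon\|$ small and $L$ large, there is $h$ such that the solution with data (1.2) is modulated on $[0,\infty)$ and*
$$|h|+\sup_{t\ge0}\|\vec g(t)\|\le C(\|\vec\varepsilon\|+e^{-c_0L}).$$

*Proof.* Let $c_0$ be smaller than the exponential rates above. Put $\delta=\|\vec\varepsilon\|+e^{-c_0L}$ and $\bar h=\Gamma_1\delta$, where $\Gamma_1\ge1$ is a large constant. Consider $|h|\le\bar h$. By (3.3), (3.7) and (3.8),
$$\|\vec g(0)\|\le C\bar h,\qquad a^+(0)=\mathsf Gh+O(\delta)+o(1)|h| .$$
Hence there is $c_1>0$, depending only on $\mathsf G$, such that for $\Gamma_1$ large,
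$$h\cdot a^+(0)>c_1\bar h^2\qquad\text{when }|h|=\bar h. \tag{5.2}$$

Let $t_*(h)\in[0,\infty]$ be the first time at which $|a^+|\ge c_1\bar h$. By Proposition 6 and continuity, the solution exists and is modulated up to that time, with $\|\vec g\|\le C\bar h<\eta_1/2$. Here $C$ does not depend on $\Gamma_1$, and $\delta$ is taken small after $\Gamma_1$ is fixed.

If $|a^+(t_*)|=c_1\bar h$, then (3.4) gives, for $\Gamma_1$ large,
$$\frac d{dt}|a^+|(t_*)\ge\alpha_0c_1\bar h-o(1)\bar h-C\delta>0 .$$

Suppose $t_*(h)<\infty$ for all $|h|\le\bar h$. This transversality makes $t_*$ continuous. So $h\mapsto a^+(t_*(h))$ is a continuous vector field on the ball with no zero. On the boundary $t_*=0$, and the field points outward by (5.2). This contradicts Brouwer's theorem. ∎

## 6. Uniqueness and regularity

Let $u$ be modulated, with path $y$. For a function $w$, write $a_t(w)=a^+_{y(t)}(\vec w(t))$. Given $\mu>0$, say that $w$ is *in the cone at time $t$* if
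$$|a_t(w)|\ge\mu\|\vec w(t)\|_* .$$
By (3.8), for $\mu$ small,
$$|a_{y(0)}^+(h\cdot\vec Z)|\ge2\mu\|h\cdot\vec Z\|_*,\qquad \|h\cdot\vec Z\|_*\ge c|h|. \tag{6.1}$$

**Lemma 8.** *There are $\mu>0$ satisfying (6.1), and constants $T,\kappa\ge1$ and $\epsilon_1>0$, such that the following holds for $\eta_1$ small and $L$ large. Let $u$ be modulated up to time $t+T$. Let $\Box w+w=Vw$ on $I=[t,t+T]$, with $\|V-f'(u)\|_{\mathcal V(I)}\le\epsilon_1$.*

*(i) If $w$ is in the cone at time $t$, then it is in the cone at time $t+T$, and $|a_{t+T}(w)|\ge2\kappa|a_t(w)|$.*

*(ii) If $w$ is not in the cone at time $t+T$, then $\|\vec w(t+T)\|_*\le\kappa\|\vec w(t)\|_*$.*

*Proof.* **One soliton.** Let $\Pi$ be the projection onto $\operatorname{span}(\vec Y_k^+)$ whose kernel consists of the vectors orthogonal to all $\vec Z_k^+$. It exists by Lemma 1, and it commutes with $e^{tJH}$.

Let $\vec v(t)=e^{tJH}\vec v_0$ with $\vec v_0\in\mathcal H\cap\ker\Pi$. Write $\vec v=\vec v^\perp+\xi\cdot\nabla\vec Q$, with $\vec v^\perp$ orthogonal to the $\partial_j\vec Q$. The quantity $\langle H\vec v,\vec v\rangle=\langle H\vec v^\perp,\vec v^\perp\rangle$ is conserved, and the $\langle\vec v,\vec Z_k^-\rangle$ decay. Lemma 1 gives $\|\vec v^\perp\|\le C\|\vec v_0\|$ for $t\ge0$. Since $\partial_t\vec v=JH\vec v^\perp$, we also have $|\dot\xi|\le C\|\vec v_0\|$. Therefore
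$$\|e^{tJH}(1-\Pi)\|_{\mathcal H\to\mathcal H}\le C(1+t).$$

For $\vec v_0\in\mathcal H_*$, let $\vec v^{\,0}$ be the free evolution in the moving frame, which preserves $\|\cdot\|_*$. Duhamel's formula reads
$$e^{tJH}\vec v_0=\vec v^{\,0}(t)+\int_0^te^{(t-t')JH}\big(0,f'(Q)v_1^0(t')\big)\,dt' .$$
The source has $\mathcal H$ norm at most $C\|\vec v_0\|_*$. Apply $1-\Pi$ to this formula, and use (2.2) for the $\Pi$ component:
$$\|e^{tJH}\vec v_0\|_*\le C\sum_ke^{\alpha_kt}|\langle\vec v_0,\vec Z_k^+\rangle|+C(1+t)^2\|\vec v_0\|_* . \tag{6.2}$$

**Several solitons.** Write $a=a_t(w)$ and $a'=a_{t+T}(w)$. We claim that there is $C_1\ge1$ such that, for every $T\ge1$,
$$|a'-e^{T\alpha}a|\le\|\vec w(t)\|_*,\qquad\|\vec w(t+T)\|_*\le C_1\big(|e^{T\alpha}a|+T^2\|\vec w(t)\|_*\big), \tag{6.3}$$
provided $\epsilon_1$, $\eta_1$ and $1/L$ are small in terms of $T$.

Let $\tilde V_n(t',x)=f'(Q_n)(x-y_n(t)-\ell_n(t'-t))$. By (P2), (3.4) and (3.6), $V-\sum\tilde V_n$ is arbitrarily small in $\mathcal V(I)$. Let $w^0$ and $w^n$ have the same data as $w$ at time $t$, with potentials $0$ and $\tilde V_n$ respectively.

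Suppose first that each $\tilde V_n$ is cut off at distance $L/8$ from its centre. For $L\gg T$, finite speed of propagation shows that $w^n-w^0$ vanishes on the supports of the other potentials. So $w^0+\sum(w^n-w^0)$ solves the equation with the summed potential exactly.

The cut-off changes the potentials by $o(1)$ in $L^\infty$. By (P1), it follows that without the cut-off,
$$\sup_I\Big\|\vec w-\vec w^0-\sum_n(\vec w^n-\vec w^0)\Big\|_*$$
is an arbitrarily small multiple of $\|\vec w(t)\|_*$. The same is true of the contribution of $\vec w^m-\vec w^0$ to the $n$-th block of $a'$ when $m\ne n$. Also, $y_n(t+T)-y_n(t)-\ell_nT$ is arbitrarily small by (3.4). Applying (2.2) and (6.2) to each $w^n$ proves (6.3).

**Choice of constants.** Take $\mu\le1/(4C_1)$ satisfying (6.1), and set $\kappa=3C_1T^2$. Choose $T$ with $e^{\alpha_0T}\ge\max(2T^2/\mu,\,4\kappa)$.

In case (i), $T^2\|\vec w(t)\|_*\le\frac12|e^{T\alpha}a|$. So (6.3) gives
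$$|a'|\ge\tfrac12|e^{T\alpha}a|\ge2\kappa|a|,\qquad\|\vec w(t+T)\|_*\le3C_1|a'|\le|a'|/\mu.$$
In case (ii), (6.3) gives
$$\|\vec w(t+T)\|_*\le C_1|a'|+2C_1T^2\|\vec w(t)\|_*\le\tfrac14\|\vec w(t+T)\|_*+2C_1T^2\|\vec w(t)\|_* .\qquad∎$$

**Lemma 9.** *There is $\varsigma>0$ such that the following holds for $\eta_1$ small and $L$ large. Let $u\ne\tilde u$ be modulated on $[0,\infty)$, with paths $y$ and $\tilde y$, and let $w=u-\tilde u$. If $|y(t)-\tilde y(t)|\le\varsigma$, then Lemma 8 applies to $w$ on $[t,t+T]$, and $w$ is not in the cone at time $t$.*

*Proof.* We have $\Box w+w=Vw$ with $V=\int_0^1f'(u-\vartheta w)\,d\vartheta$, and $w\in L^r$ on bounded time intervals by Sobolev's inequality. On $[t,t+T]$, (3.4) gives $\|\vec w\|\le C\varsigma+o(1)$. So by (P2), Lemma 8 applies when $\varsigma$ is small.

Suppose $w$ is in the cone at time $t$. At that time $\vec w=\vec R(y)-\vec R(\tilde y)+O(\eta_1)$ in $\mathcal H$. By (3.9) and (3.7),
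$$c|y-\tilde y|-C\eta_1\le\|\vec w\|_*\le\mu^{-1}|a_t(w)|\le C\mu^{-1}\big((\varsigma+e^{-cL})|y-\tilde y|+\eta_1\big).$$
For $\varsigma$ small in terms of $\mu$, this gives $|y(t)-\tilde y(t)|\le C\eta_1/\mu$. By (3.4), $|y-\tilde y|(t+T)=o(1)\le\varsigma$.

By Lemma 8(i), the argument can be repeated at $t+T$, $t+2T$, and so on. Hence $|a_{t+jT}(w)|\ge(2\kappa)^j|a_t(w)|$ for all $j$. Since $\vec w$ is bounded, $a_t(w)=0$, and the cone condition gives $\vec w(t)=0$. This contradicts $u\ne\tilde u$. ∎

### Proof of Theorem A

Fix $\eta_1\le\varsigma/2$ small enough for all the preceding results. Choose $\eta_0$ smaller than $c\eta_1$, with $c$ from (3.10). Next choose $h_0$ small, and finally $\delta_0$ small and $L_0$ large. We arrange that all data (1.2) satisfy $|y(0)-y^0|+\|\vec g(0)\|<\eta_1$, and that $C_0(\delta_0+e^{-c_0L_0})<\min(\eta_0,h_0)$.

*Uniqueness and the Lipschitz bound.* Suppose $(\vec\varepsilon,h)$ and $(\vec\varepsilon\,',h')$ give solutions modulated on $[0,\infty)$. Their difference $w$ has data
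$$\vec w(0)=\vec\varepsilon-\vec\varepsilon\,'+(h-h')\cdot\vec Z.$$
By Lemma 9, $|a_0(w)|\le\mu\|\vec w(0)\|_*$; this also holds if $w=0$. Together with (6.1), this gives
$$|h-h'|\le C\|\vec\varepsilon-\vec\varepsilon\,'\|_* . \tag{6.4}$$
So the $h$ of Proposition 7 is unique. Call it $\mathbf h(\vec\varepsilon)$.

*Parts (a) and (b).* Part (a) follows from Proposition 7, (3.3) and (3.4). If $|h|\le h_0$ and $h\ne\mathbf h(\vec\varepsilon)$, then by (6.4) the solution is not modulated on $[0,\infty)$. Hence $\|\vec g(t)\|=\eta_1$ at some $t>0$, and (3.10) gives (b).

*$C^1$ regularity.* Fix $\vec\varepsilon_*$, and let $u_*$ be the corresponding solution in (a). For $j\ge1$ and $\vec v\in\mathcal H_*$, set $\mathcal F_j\vec v=a_{jT}(w)$, where
$$\Box w+w=f'(u_*)w,\qquad\vec w(0)=\vec v,$$
and $a_t$ refers to the path of $u_*$. By (6.1) and Lemma 8(i),
$$|\mathcal F_j(h\cdot\vec Z)|\ge c(2\kappa)^j|h|. \tag{6.5}$$
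So there is a bounded linear map $\mathcal T_j:\mathcal H_*\to\mathbb R^{\mathsf k}$ with $\mathcal F_j(\vec v+(\mathcal T_j\vec v)\cdot\vec Z)=0$ for all $\vec v$.

Let $\vec\varepsilon,\vec\varepsilon\,'$ lie in a small $\mathcal H$-neighbourhood of $\vec\varepsilon_*$, depending on $j$. Let $w$ now be the difference of the corresponding solutions in (a). By (6.4) and continuous dependence, both solutions and their paths are as close as we wish to those of $u_*$ on $[0,jT]$. Lemma 9 and Lemma 8(ii) then give
$$\|\vec w(jT)\|_*\le\kappa^j\|\vec w(0)\|_*.$$
After shrinking the neighbourhood, (P1) and (P2) give $|\mathcal F_j\vec w(0)|\le C\kappa^j\|\vec w(0)\|_*$, with $C$ independent of $j$. Combining this with (6.4) and (6.5),
$$|\mathbf h(\vec\varepsilon)-\mathbf h(\vec\varepsilon\,')-\mathcal T_j(\vec\varepsilon-\vec\varepsilon\,')|\le C2^{-j}\|\vec\varepsilon-\vec\varepsilon\,'\| .$$
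Hence the $\mathcal T_j$ converge in operator norm on $\mathcal H$, and $\mathbf h$ is strictly differentiable at $\vec\varepsilon_*$. A map that is strictly differentiable at every point of an open set is $C^1$. ∎

## 7. Proof of Theorem B

Since $H^1(\mathbb R)\subset L^\infty$, Picard iteration shows that (1.3) is locally well posed in $\vec R(y^0)+\mathcal H$. Condition (S) holds with $\beta=\min(\ell_{n+1}-\ell_n)$. The laws (2.1) hold, with the same proof, for
$$e=\tfrac12(u_t^2+u_x^2)+U(u),\qquad\lambda=u_t^2-e.$$
We check each ingredient of Proposition 6.

*Lemma 1.* The essential spectrum of $\mathcal L_n=-\partial_x^2+U''(q_n)$ starts at $\min(U''(\omega_{n-1}),U''(\omega_n))>0$. Its kernel contains $q_n'$, which has no zero. So $0$ is its lowest eigenvalue and is simple. Lemma 1 holds with $k_n=0$, and with $U''(Q_n)$ in place of $1-f'(Q_n)$.

*Lemmas 2 and 3.* Kinks approach their vacua exponentially. Hence
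$$U(R)-\sum U(Q_n)\quad\text{and}\quad U'(R)-\sum U'(Q_n)$$
are $O(e^{-cL})$ in $L^1\cap L^\infty$. This replaces (3.5).

Replace $1-\sum V_n$ by $U''(R)$, and (3.6) by Taylor's formula. The bounded function $U''(R)$ equals $U''(Q_n)+o(1)$ on $\{|x-y_n|\le\rho L\}$. It is bounded below by a positive constant where $|x-y_n|\ge\rho L/2$ for all $n$. These are the only properties of the potential used in the two proofs.

*Proposition 4.* The set $\Omega(t)$ has $N+1$ components. Number them $0,\dots,N$ from the left, and set $v=u-\omega_j$ on the $j$-th. Replace $u^2$ by $v^2$ in (4.1), in $\epsilon_{\mathsf C}$ and in (4.5). The last replacement makes sense because $\Box\phi_b$ vanishes on the cores.

On each exterior cube, $|v|\le C\epsilon_{\mathsf C}^{1/2}$. So $e$ is pointwise comparable there to $u_t^2+u_x^2+v^2$. This gives the last two bounds of (4.2), with other positive constants.

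The identity for $\frac14\frac{d^2}{dt^2}\int v^2\psi$ in Step 4 holds with
$$G=\tfrac12vU'(\omega_j+v)-U(\omega_j+v)=O(|v|^3).$$
Thus $\int_{\mathsf C}|G|\le C\epsilon_{\mathsf C}^{3/2}$, and Steps 4–6 apply with $\theta=\frac12$. The construction of the weights does not involve the equation.

Proposition 6 therefore holds with no $a^+$ term. As long as $u$ is modulated,
$$\|\vec g(t)\|\le C(\|\vec\varepsilon\|+e^{-cL}).$$
For $\delta_0$ small and $L_0$ large, the right side is less than $\eta_1/2$. So $u$ exists and is modulated for all $t\ge0$. The bounds on $y$ are (3.3) and (3.4). ∎
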